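\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem*{thm}{Main Theorem}
\newtheorem*{lem}{Main Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Non-Local Connectivity of Hyperbolic Components of Rational Maps and Newton Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Milnor's dichotomy for hyperbolic components of rational maps with connected Julia sets, in every degree. Either the component is of disjoint type, and its closure and boundary are semi-algebraic, or neither its closure nor its boundary is locally connected. The second conclusion also holds for every hyperbolic component of Newton maps in which a cycle other than a root attracts at least two critical points.
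\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the topology of the boundaries of hyperbolic components, for rational maps and for Newton maps.

Write $\mathrm{Rat}_d$ for the space of rational maps of degree $d\ge2$, and $\mathrm{rat}_d$ for its quotient by M\"obius conjugation. A map is \emph{hyperbolic} when each critical point lies in the basin of an attracting cycle. Throughout, superattracting cycles count as attracting, and critical points are counted with multiplicity. The \emph{hyperbolic components} are the connected components of the open set of hyperbolic classes. A component is of \emph{disjoint type} if its maps have $2d-2$ attracting cycles. When the Julia sets are connected, the component is modelled on a space of Blaschke products \cite{Mc88,Mi12}. Much less is known about its boundary.

In 2014 Milnor proposed a dichotomy. He showed that the closure and the boundary of a component of disjoint type are semi-algebraic, and he conjectured that otherwise they are not even locally connected. He formulated this first for polynomials \cite{Mi14a} and then for algebraic families of rational maps \cite{Mi14b}. We prove the conjecture for the components of $\mathrm{rat}_d$ with connected Julia sets.

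\medskip
\noindent{\bf Regularity results.} Boundedness of components of disjoint type was studied by Epstein \cite{Ep}, Nie--Pilgrim \cite{NP} and Dudko--Luo \cite{DL}. The argument in \cite{NP} starts from semi-algebraicity. In polynomial families defined by periodic critical relations, where the multipliers cannot vary, Cao, Wang and Yin \cite{CWY} showed that capture components are bounded by topological spheres. For bounded polynomial components not of disjoint type, Gao, Wang and Wang \cite{GWW} showed that the locally connected part of the boundary has full Hausdorff dimension.

\medskip
\noindent{\bf Irregularity results.} Parabolic implosion destroys local connectivity of the cubic connectedness locus \cite{La}, of the multicorns \cite{HS}, and of the bundle of filled Julia sets over the Mandelbrot set \cite{Wa}. Luo \cite{Lu} found self-bumps on the boundary of the main polynomial component. On the Kleinian side of Sullivan's dictionary, Bromberg \cite{Br} and Magid \cite{Mag} proved that deformation spaces of surface groups need not be locally connected.

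\medskip
\noindent{\bf Newton maps.} Let $\mathrm{NM}_d$ be the space of maps $z-P/P'$, where $P$ has $d$ simple roots, and let $\mathrm{nm}_d$ be its quotient by affine conjugation. The roots are superattracting fixed points. The remaining $d-2$ critical points, the zeros of $P''$, are called \emph{additional}. The Julia set of a Newton map is always connected \cite{Sh09}. Gao and Nie \cite{GN} completed the work of \cite{NP} by deciding which hyperbolic components of $\mathrm{nm}_4$ are bounded.

\subsection{Main result}
Let $\mathcal M$ be $\mathrm{rat}_d$ or $\mathrm{nm}_d$. Closures and boundaries are taken in $\mathcal M$, and we write $f\in\HH$ for $[f]\in\HH$. In $\mathrm{rat}_d$ we call every attracting cycle \emph{free}. In $\mathrm{nm}_d$ the free cycles are the attracting cycles other than the roots.

\begin{thm}
Let $\HH\subset\mathcal M$ be a hyperbolic component whose maps have connected Julia sets. If some free cycle attracts at least two critical points, then neither $\overline\HH$ nor $\partial\HH$ is locally connected.

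In particular, for such a component with connected Julia sets in $\mathrm{rat}_d$, and with no assumption on its cycles, the following are equivalent:
\begin{enumerate}
\item $\HH$ is of disjoint type;
\item $\overline\HH$ and $\partial\HH$ are semi-algebraic;
\item $\overline\HH$ is locally connected;
\item $\partial\HH$ is locally connected.
\end{enumerate}
\end{thm}

The theorem comes from a statement about Lavaurs phases. Put $\omega=e^{2\pi i/q}$ with $q\geq2$, and
\[
\lambda_n(\sigma)=\omega\exp\frac{2\pi i}{q(n-\sigma)} .
\]
Note that $|\lambda_n(\sigma)|<1$ exactly when $\im\sigma>0$. Suppose $f_*$ has a single indifferent cycle, with multiplier $\omega$. For $f$ near $f_*$ let $\lambda(f)$ be the multiplier of its continuation. We call $\sigma\in\C$ a \emph{phase of $\HH$ at $f_*$} if there are maps $f_j\in\HH$ tending to $f_*$, multiples $n_j\to\infty$ of $q$, and numbers $\sigma_j\to\sigma$ such that $\lambda(f_j)=\lambda_{n_j}(\sigma_j)$.

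\begin{lem}
Suppose that the maps in $\HH$ have connected Julia sets and that some free cycle attracts at least two critical points. For every sufficiently large prime $q$ there is $f_*\in\partial\HH$ with a single indifferent cycle, of multiplier $\omega$, such that:
\begin{enumerate}
\item $|\lambda(f)|<1$ for all $f\in\HH$ near $f_*$;
\item some real phase $\sigma_*$ of $\HH$ at $f_*$ is separated from $\infty$, within the closed upper half-plane, by a compact path $\Gamma$ that contains no phase.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of the Main Theorem]
The function $\lambda$ descends to a continuous function near $[f_*]$ in $\mathcal M$. Let $U$ be the component of $\{\im\sigma\ge0\}\setminus\Gamma$ containing $\sigma_*$. Suppose $[f_*]$ has connected neighborhoods $V_k$ in $\overline\HH$ that shrink to a point. Since $\sigma_*$ is a phase, $\lambda(V_k)$ meets $\lambda_n(U)$ for some multiple $n\ge k$ of $q$. The set $\lambda(V_k)$ is connected, lies in the closed unit disk, and contains $\omega\notin\lambda_n(U)$. So it meets $\lambda_n(\Gamma)$. Approximating by maps in $\HH$ and letting $k\to\infty$, we get a phase on $\Gamma$, a contradiction.

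A point of $\HH$ near $[f_*]$ is joined to $\partial\HH$ by a short path in $\overline\HH$. So small connected neighborhoods of $[f_*]$ in $\partial\HH$ would give small connected neighborhoods in $\overline\HH$. Hence $\partial\HH$ is not locally connected either.

For the equivalence, (1) implies (2) by Milnor \cite{Mi14b}, and semi-algebraic sets are locally connected. If (1) fails, then some cycle attracts two critical points, so (3) and (4) fail.
\end{proof}

\subsection{Idea of proof of the Main Lemma}
Looking for an isolated piece in the set of phases follows Bromberg's strategy \cite{Br}. Milnor \cite{Mi14a,Mi14b} suggested parabolic implosion, at a map with a critical point landing on the parabolic point, as the source of the phenomenon. We obtain such a map $f_0\in\partial\HH$ from the pinching theorem of Cui and Tan. We then move one critical value along a path inside the attracting basin until, after passing through the parabolic gate, it lands on the attracting cycle. While that relation holds, Fatou's theorem keeps the map hyperbolic, so we can lower the phase to the real axis without leaving $\HH$.

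The main difficulty is to exclude the phases on $\Gamma$. A rational map has no basin of infinity to which a critical point could be sent, and the basin of our cycle may be the whole Fatou set. We use two mechanisms. If an immediate basin contains two critical points, we steer $\HH$ into the cusp of a small cardioid, and $\Gamma$ runs through the cardioid. Otherwise $\Gamma$ comes from a spiral that the immediate basins cannot reach. Producing the spiral requires a semicontinuity statement for these basins and a rigidity statement for multipliers.

\subsection{Quartic Newton maps and the scope of the result}
In the classification of \cite{NP}, both additional critical points are attracted to free cycles exactly for the types A, B, C and D. Components of type D are semi-algebraic. By the Main Theorem, no component of type A, B or C has locally connected closure or boundary.

We do not treat components with disconnected Julia sets, or arbitrary algebraic subfamilies. Nor do we treat Newton components in which every free cycle attracts only one critical point while some additional critical point converges to a root.

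\subsection{Outline}
Section \ref{pre} constructs $f_0$ and a two-dimensional family through it. Section \ref{imp} contains the implosion estimates and produces phases. Section \ref{cusp} proves the Main Lemma when an immediate basin contains two critical points. Section \ref{top} studies basins of degree two, and Section \ref{cap} proves the remaining case.

\section{Complex analytic preliminaries}\label{pre}

From now on $\HH$ satisfies the hypotheses of the Main Lemma.

\subsection{Accesses}
Let $g\in\HH$. Its Fatou components are simply connected and have locally connected boundaries, and only finitely many exceed a given positive diameter \cite[\S19]{Mi06}. An \emph{access} at $y\in J(g)$ is a prime end of a Fatou component that lands at $y$. As $g$ is a local homeomorphism near $J(g)$, it maps the accesses at $y$ bijectively to those at $g(y)$, preserving cyclic order.

Suppose $y$ is periodic. The accesses at $y$ from a periodic component form a compact invariant set on which an expanding circle map is injective, hence a finite set. Every access at $y$ is eventually mapped to such an access. Therefore \emph{the accesses at a periodic point are finite in number, come from periodic components, and have a common period.}

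\subsection{A special map in the component}
We choose a free cycle, of period $p$, according to two cases.

\smallskip
\noindent{\bf Case I.} Some free cycle has at least two critical points in its immediate basin. We choose such a cycle.

\noindent{\bf Case II.} Every free cycle has exactly one critical point in its immediate basin. We choose a free cycle that attracts a further critical point.

\begin{lemma}\label{special}
There is $g\in\HH$, with critical points $c_1$ and $c_2$, such that:
\begin{enumerate}
\item the chosen cycle is not superattracting, and all other attracting cycles are;
\item $c_1$ lies in the immediate basin of the chosen cycle and has infinite orbit, and every critical point either lands on $c_1$ or has finite orbit;
\item $c_2$ lands on the chosen cycle. In Case I it is simple, and it is the only critical point of the immediate basin with finite orbit.
\end{enumerate}
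\end{lemma}

\begin{proof}
Uniformize the finitely many Fatou components that meet a critical orbit. By quasiconformal surgery, any choice of proper self-maps of the disk that fix $0$ and have the right degrees is realized within $\HH$ \cite{Mc88,Mi12}. Off the chosen cycle we take power maps. This keeps the roots superattracting, so a Newton map remains a Newton map.

Let $B_0,\dots,B_{p-1}$ be the maps along the cycle, with $B_0$ of largest degree $D$. If $D=2$, take $B_0(z)=z(z-a)/(1-az)$ with $0<a<1$, and let $c_1$ be its critical point.

If $D\ge3$, restrict $w^{D-1}(w-1)$ to the preimage of a large disk. Let $c_1$ be the critical point $w=0$, and let $c_2$ be the other one, which is simple. Uniformize so that the origin of the range is the image of $c_2$, and the origin of the domain is another point of the same fiber. This defines $B_0$.

Now choose $B_{p-1},\dots,B_1$ in turn. Each is the identity, or has a single critical value, which the maps already chosen carry to $c_1$. There is one exception: if $D=2$ in Case I, we carry one of these critical values to $a$ instead, and call its critical point $c_2$. In Case II, $c_2$ is any critical point of the basin outside the immediate basin.

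No $B_i$ is critical at $0$. So the cycle attracts an infinite critical orbit, which must be that of $c_1$.
\end{proof}

Fix this $g$. Let $\Omega$ be the Fatou component containing $c_1$, and let $\alpha_g\in\Omega$ be the attracting periodic point. For a map $f$ we write $G_f=f^p$, or just $G$.

\subsection{Pinching}
In the quotient torus of the chosen cycle, take a closed geodesic that avoids the orbit of $c_1$ and lifts near $\alpha_g$ to $q$ arcs permuted by $G$ with rotation number $1/q$. Extended backward, these arcs land at repelling periodic points. Let $x$ be one of these points. The whole cycle carries $pq$ such arcs.

\begin{lemma}\label{distinct}
For every large prime $q$, the $pq$ arcs land at distinct points.
\end{lemma}

\begin{proof}
The $q$ arcs in $\Omega$ define distinct accesses. Otherwise they would all define the same one, and $G$ would preserve their linear order there. The accesses at the finitely many fixed points of $G$ have bounded periods. So for large $q$ the period of $x$ under $g$ is $qp'$, with $p'$ dividing $p$, and the $q$ arcs in $\Omega$ have distinct endpoints.

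If $p'<p$, then $g^{qp'}$ fixes these endpoints. It carries the arcs to $q$ arcs in another component, preserving their cyclic order at the center. But two such configurations that share only their $q\ge3$ endpoints induce opposite cyclic orders. Hence $p'=p$.
\end{proof}

Fix such a $q\ge5$. In Case II it will be required to be larger, depending only on $g$. A \emph{star} is a connected component of the union of the closures of all lifts of the geodesic. By Lemma \ref{distinct}, each star consists of finitely many arcs that issue from a preimage of the cycle, its \emph{center}, and have distinct endpoints. So no finite union of stars separates the sphere. Thus the non-separating hypothesis of the pinching theorem holds, and the theorem reads as follows.

\begin{theorem}[Cui--Tan {\cite[Theorem 1.5 and its proof]{CT}}; see also {\cite[Appendix B]{Zh}}]\label{pinch}
The pinching path $g_s=h_s\circ g\circ h_s^{-1}$ along this geodesic converges, as $s\to\infty$, to a geometrically finite rational map $f_0$. The quasiconformal maps $h_s$ converge uniformly to a semiconjugacy $h$ from $g$ to $f_0$, with $h(J(g))=J(f_0)$. The nontrivial fibers of $h$ are the stars.
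\end{theorem}

We normalize by fixing the positions of three repelling periodic points outside the stars. For Newton maps one of them is $\infty$. The maps $g_s$ and $f_0$ are then Newton maps, since they have $d$ superattracting fixed points.

The point $\alpha=h(\alpha_g)$ is parabolic, with period $p$ and multiplier $\omega$. The map $h$ takes the basin of the chosen cycle, minus the stars, homeomorphically onto the parabolic basin. Since there is only one infinite critical orbit, $\alpha$ has exactly $q$ attracting petals, and all other non-repelling cycles of $f_0$ are superattracting. We keep the names $c_1,c_2$ for the corresponding critical points of $f_0$. For $f$ near $f_0$, let $\alpha(f)$ be the continuation of $\alpha$ and $\lambda(f)$ its multiplier.

\begin{lemma}\label{cycles}
If $f\in\HH$ is near $f_0$, its attracting cycles are that of $\alpha(f)$ and the continuations of the attracting cycles of $f_0$.
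\end{lemma}

\begin{proof}
The periods of the attracting cycles are the same throughout $\HH$. The attracting cycles of $f_0$ persist, which leaves one cycle of period $p$. It cannot be close to a repelling cycle of $f_0$, so it is the cycle of $\alpha(f)$.
\end{proof}

The map $f_*$ will be close to $f_0$, so this gives part (1) of the Main Lemma.

\subsection{A two-dimensional family}
Mark $\alpha$ and the critical points. For Newton maps, mark only the additional critical points. There are $\dim\mathcal M$ marked critical points. At $f_0$, each marked point $c$ other than $c_1$ and $c_2$ satisfies a relation
\[
f^k(c)=c_1,\qquad f^k(c)=\alpha,\qquad\text{or}\qquad f^k(c)=f^l(c),
\]
the last being used for those attracted to other cycles. Let $S$ be a small neighborhood of $f_0$ in the algebraic set defined by one such relation for each $c$, together with the normalization. It contains $g_s$ for large $s$.

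Fix $m$ with $f_0^m(c_2)=\alpha$. Let $z$ be a local coordinate centered at $\alpha(f)$ and holomorphic in $f$, and put $t(f)=z(f^m(c_2))$.

\begin{proposition}\label{surface}
The space $S$ has pure dimension two, and it can be chosen so that $(t,\lambda)$ is a finite open map of $S$ onto a bidisk. A map $f\in S$ with $|\lambda(f)|<1$ is hyperbolic if $c_2$ lands on $\alpha(f)$.
\end{proposition}

\begin{proof}
By counting equations, every local component of $S$ has dimension at least two. So it suffices to show that $f_0$ is isolated in $\{t=0,\lambda=\omega\}$. If not, this set contains an algebraic curve through $f_0$. Along the curve, all critical orbits that do not land on $c_1$ have bounded length, so the parabolic cycle attracts $c_1$. Every attracting cycle is then superattracting, of bounded period. By McMullen \cite{Mc87}, an algebraic family whose attracting cycles have bounded periods is trivial or consists of Latt\`es maps. The normalization excludes the first possibility, and the parabolic cycle excludes the second.

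For the last claim, $\alpha(f)$ must attract an infinite critical orbit, and only the orbit of $c_1$ is available.
\end{proof}

We write $S_\omega$ for the curve $\{\lambda=\omega\}\subset S$.

We shall move in $S$ by the following \emph{lifting principle}. Let $e_s$ be a continuous family of holomorphic functions on an open subset of $S$, and let $\lambda^s$ be a path, where $s$ ranges over a compact interval. Suppose the solutions $(f,s)$ of $e_s(f)=0$, $\lambda(f)=\lambda^s$ form a compact set. Then each solution at the initial time begins a path of solutions over the whole interval. Indeed, the fibers of $\lambda$ contain no compact curves, so the solutions are isolated for each $s$. Hence $(f,s)\mapsto(e_s(f),\lambda(f)-\lambda^s,s)$ is discrete and open near them, and such maps lift paths \cite{Fl}.

\section{Parabolic implosion and phases}\label{imp}

\subsection{The gate and the trap}
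Let $f$ be any map near $f_0$, not necessarily in $S$. Put $\mu=\lambda^{-q}$ and $\eta=\mu-1$. Remove the non-resonant terms of $G_f$ up to order $3q$ and rescale $z$, holomorphically in $f$. In the coordinate $Z=z^{-q}$, the map $G_f$ becomes
\begin{equation}\label{nf}
Z'=\mu Z+1+\beta\,\frac{1+\eta Z}{Z}+O(Z^{-2}),\qquad \beta=\beta(f).
\end{equation}
We identify points near $\alpha(f)$ with their $z$-coordinates. We take $\log Z$ with its cut on the negative imaginary axis.

When $\lambda(f)=\omega$, let $\mathcal B_f$ be the parabolic basin of $\alpha(f)$ under $G_f$. Let $\phi_f:\mathcal B_f\to\C$ satisfy $\phi_f\circ G_f=\phi_f+1$, with $\phi_f=Z-\beta\log Z+o(1)$ in the attracting petals. Let $\mathcal P$ be the attracting petal around $\arg z=0$, and $\mathcal V$ the repelling petal around $\arg z=\pi/q$. Let $\psi_f:\C\to\widehat\C$ satisfy $\psi_f(w+q)=G_f^q(\psi_f(w))$, with $\psi_f^{-1}=Z-\beta\log Z+o(1)$ in $\mathcal V$. We drop the subscript when $f=f_0$.

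For a large constant $M$, define the \emph{trap}
\[
T_f=\{\alpha(f)\}\cup\{|Z|\ge M,\ \im Z\ge|Z|/2\}.
\]

\begin{lemma}\label{gate}
There are $M$ and a neighborhood of $f_0$ with the following property. Suppose $f_j\to f$ in this neighborhood and $\lambda(f_j)=\lambda_{n_j}(\sigma_j)$, where $n_j\to\infty$ in $q\mathbb N$ and $\sigma_j\to\sigma$.
\begin{enumerate}
\item For $k\in q\mathbb Z$, we have $G_{f_j}^{n_j+k}\to\psi_f(\phi_f+\sigma+k)$ locally uniformly on $\mathcal P$.
\item If $\im\sigma>1$, then for large $j$ the point $\alpha(f_j)$ attracts $T_{f_j}$. It also attracts any given compact subset of $\{\im\phi_f+\im\sigma\ge2M\}\subset\mathcal B_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lavaurs' theorem \cite{La,Sh98}. We derive both parts from one estimate, which also fixes the normalizations. Drop the index $j$, and put $\tau=n-\sigma$ and $W=1+\eta Z$, so that $\mu=e^{-2\pi i/\tau}$. Consider the region where $|Z|$ is large and $|W|\ge1/2$, slit along $1/2\le W\le1$. There define
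\[
\Phi=\frac{i\tau}{2\pi}\log W-\beta\log\frac ZW\pmod\tau ,
\]
where the second logarithm is single-valued. As $n\to\infty$, we have $\Phi\to Z-\beta\log Z$ locally uniformly. From \eqref{nf},
\[
\log\frac{W'}W=\log\mu+\frac{\eta\beta}Z+O\Big(\Big|\frac{\eta^2}{Z}\Big|+\Big|\frac{\eta}{Z^2}\Big|\Big),\qquad
\log\frac{Z'}{W'}-\log\frac ZW=\frac1Z+O\Big(\Big|\frac\eta Z\Big|+\frac1{|Z|^2}\Big).
\]
Hence
\[
\Phi(Z')=\Phi(Z)+1+O(|\eta/Z|+|Z|^{-2}).
\]
Fix a large $W_0$. Where $|W|\le W_0$, the size of $Z$ is comparable to the distance from $\Phi$ to $\tau\mathbb Z$. So along $O(n)$ consecutive iterates with $|W|\le W_0$ and $|Z|\ge r$, the errors add up to $O(1/r)+o(1)$.

An orbit starting near $Z=r$ therefore makes one turn along $|W|\approx1$ without meeting the slit. After about $n-2r$ steps it is near $Z=-r$. By then $\Phi$ has changed by the number of steps minus $\tau$, up to $O(1/r)+o(1)$. Letting $n\to\infty$ and then $r\to\infty$ gives (1).

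For (2), consider the single-valued height
\[
|\tau|\im(\Phi/\tau)=\frac{|\tau|}{2\pi}\log|W|+O(\log|Z|)\qquad(|W|\le W_0).
\]
It is at most $C|Z|$. It is bounded above within a bounded $Z$-distance of the slit, and where $|W|\le3/4$. It is at least $|Z|/C$ on the trap. Each step raises it by $\im\sigma/|\tau|$, up to the errors just estimated.

So if $M$ is large, an orbit starting in the trap stays away from the boundary of the region and gains height at least $1/2$ every $n$ steps, until $|W|\ge W_0$. From then on $|W|$ grows geometrically, because $\log|\mu|=2\pi\im\sigma/|\tau|^2$ dominates $O(\eta/Z)=O(|\tau|^{-2}/|W|)$. Thus the orbit converges to $\alpha(f_j)$.

Finally, if $|\operatorname{Re}w|\le q$ and $\im w\ge2M$, then $\psi_f(w)$ is interior to the trap. So the last claim follows from (1).
\end{proof}

\subsection{Routes and roads}
In this subsection $G=f_0^p$. A \emph{vertex} is an iterated $G$-preimage of $\alpha$. A \emph{route} is a path in the union of $\mathcal B$ and the vertices that meets vertices at finitely many times. Near each such time we require that an iterate of $G$ maps it to a path that reaches and leaves $\alpha$ tangentially to the $q$ rays $Z\in i\mathbb R_+$.

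An \emph{infinite route} is a route followed by a tail. The tail consists of the successive images of a route under a contracting inverse branch at a repelling periodic point, together with that point. We also allow a univalent pullback of such a tail.

\begin{lemma}\label{routes}
\begin{enumerate}
\item Let $A\subset\Omega$ be a path between two centers that meets the stars at finitely many times. Every neighborhood of $h(A)$ contains a route with the same endpoints.
\item Every route starting at $\alpha$ lies in $h(\Omega)$.
\item Let $\varrho$ be a finite or infinite route that starts at $\alpha$ and does not return to it. After a small perturbation, it has pullbacks $\varrho_j$ under $G^j$ that start at $\alpha$ and shrink to $\alpha$ as $j\to\infty$. For large $j$, the set $\varrho_j\setminus\{\alpha\}$ lies in a repelling petal, and every petal occurs.
\end{enumerate}
\end{lemma}

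\begin{proof}
(1) The path $h(A)$ lies in $\mathcal B$ except at finitely many vertices. A point of $\Omega$ close to a point of a star has its forward orbit close to the stars. So near each vertex, $h(A)$ lies in the pullback of an arbitrarily small attracting petal, and we reroute it there.

(2) The $q$ petals at $\alpha$ come from the $q$ sectors of $\Omega$ at $\alpha_g$. By pulling back, all the petals at a vertex of $h(\Omega)$ lie in $h(\Omega)$.

(3) A short initial segment of $\varrho$ lies in a repelling petal, so its pullbacks shrink to $\alpha$. Perturb the rest so that it avoids the postcritical points in $\mathcal B$. It is then covered by finitely many disks whose pullbacks have bounded degree. These pullbacks shrink by the Shrinking Lemma \cite{LM}. So the backward orbits converge uniformly to $\alpha$, and they do so in repelling petals. The local inverse of $G$ permutes these petals cyclically.
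\end{proof}

\begin{definition}
A \emph{road} consists of a path $\xi:[0,1]\to\C$ and paths $\varrho_f$, for $f\in S$ near $f_0$, continuous in $(f,s)$ and holomorphic in $f$, such that:
\begin{enumerate}
\item $\psi$ is univalent near $\xi$, $\varrho_{f_0}=\psi\circ\xi$, and $\im\xi(0)\ge2M+1$;
\item for some compact $K\subset\mathcal B$, each point $\varrho_f(s)$ with $s<1$ is mapped into $K\cup T_f$ by an iterate of $G_f$.
\end{enumerate}
A \emph{stop} is a time $s$ at which $\varrho_f(s)$ lands on $\alpha(f)$ for all $f$.
\end{definition}

Suppose a route $\varrho_j$ from Lemma \ref{routes}(3) lies in $\mathcal V$, and no vertex on it has a critical point in its forward orbit. After deleting a short initial segment, it gives a road. Near a vertex that $G^k$ maps to $\alpha$, define $\varrho_f$ by keeping the $z$-coordinate of $G_f^k\circ\varrho_f$ constant in $f$. Away from the vertices, interpolate to the unmoved path. For an infinite route, move the first piece of the tail in this way, and the later pieces by the perturbed inverse branches. All these pieces have the same forward images, so one $K$ suffices. The stops are the times of the vertices.

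\subsection{Following a road}
Let $R\in q\mathbb N$ be large, and put
\[
z_R(u)=\big(R+\beta(f_0)\log R+u\big)^{-1/q}\in\mathcal P,\qquad S_R=\{f\in S:|t(f)|<2R^{-1/q}\}.
\]
From now on $n\in q\mathbb N$ is large depending on $R$. The symbol $o(1)$ denotes a quantity that tends to $0$ when first $n\to\infty$ and then $R\to\infty$.

On $S_\omega\cap S_R$, the difference $\beta(f)-\beta(f_0)$ is bounded by a negative power of $R$. So there $\phi_f(z_R(u))=R+u+o(1)$. By Lemma \ref{gate}(1),
\begin{equation}\label{transit}
G_f^{n-R}(z_R(u))=\psi(u+\sigma)+o(1)\qquad\text{if } f\in S_R,\ \lambda(f)=\lambda_n(\sigma),
\end{equation}
uniformly for bounded $u$ and $\sigma$.

Fix a road. For $f$ as in \eqref{transit}, there is a unique $u_f(s)=\xi(s)-\sigma+o(1)$ with $G_f^{n-R}(z_R(u_f(s)))=\varrho_f(s)$. Define a path $\Lambda_f:[-1,1]\to\widehat\C$, holomorphic in $f$, as follows. On $[-1,0]$ it runs from $\alpha(f)$ along $z_R(u_f(0)+iy)$, with $y$ decreasing from $\infty$ to $0$. On $[0,1]$ it equals $z_R(u_f(s))$.

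\begin{proposition}\label{reach}
There is $\delta_0>1$, depending only on the road, such that the following hold for large $R$.
\begin{enumerate}
\item If $f\in S_R$ and $\lambda(f)=\lambda_n(i\delta_0)$, then $c_1$ and all $\Lambda_f(s)$ with $s<1$ are attracted to the cycle of $\alpha(f)$. For each $s<1$, some such $f$ lies in $\HH$ and satisfies $t(f)=\Lambda_f(s)$.
\item Suppose the stops accumulate at $1$, and let $\sigma_*\in\mathbb R$ be given before $R$. Then there is $f_*\in S_\omega$ at which $\sigma_*$ is a phase of $\HH$, such that
\[
t(f_*)=z_R\big(\xi(1)-\sigma_*+o(1)\big),\qquad \psi_{f_*}\big(\phi_{f_*}(t(f_*))-R+\sigma_*\big)=\varrho_{f_*}(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Add an iterate of $c_1$ to $K$, and choose $\delta_0>1$ with $\im\phi+\delta_0\geq2M+1$ on $K$. By Lemma \ref{gate}(2), $c_1$ and the points $\Lambda_f(s)$ with $0\le s<1$ are attracted. The part of the half-line with $y\ge R$ lies in the trap. On the rest of it, $\im\phi_f+\delta_0\ge2M$ for all the limit maps $f\in S_\omega$, because $\im\xi(0)\ge2M+1$. So the half-line is attracted too.

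Start at a map $g_s\in S$ of the pinching path. Keep $t=0$, and move $\lambda$ within the unit disk to $\lambda_n(i\delta_0)$. By Proposition \ref{surface} we stay in $\HH$. Now fix $\lambda$ and solve $t(f)=\Lambda_f(s)$ as $s$ increases from $-1$. The lifting principle applies, since $|\Lambda_f|\le\frac32R^{-1/q}$. Along the resulting path all critical points are attracted, so it stays in $\HH$. This proves (1).

Let $s$ be a stop. Keep $t(f)=\Lambda_f(s)$, and move $\sigma$ along a segment from $i\delta_0$ to $\sigma_*+i/n$. The point $c_2$ lands on $\alpha(f)$ throughout, so we stay in $\HH$ by Proposition \ref{surface}. Let $n\to\infty$ and $s\to1$, and pass to a limit $f_*$. Lemma \ref{gate}(1) gives the last equation.
\end{proof}

If $f_*\in S_\omega\cap S_R$ and $t(f_*)\in\mathcal P$, then $c_1$ and $c_2$ are both in the parabolic basin. So $f_*$ has a single indifferent cycle. It remains to construct $\Gamma$.

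\section{Two critical points in an immediate basin}\label{cusp}

\begin{proof}[Proof of the Main Lemma in Case I]
\emph{Step 1: a quadratic return map.} Join $\alpha_g$, within $\Omega$, to a point that an iterate of $g$ maps to $c_2$. Lemma \ref{routes} gives a route in $\mathcal V$. Stop it at the first vertex $\psi(y)$ whose orbit contains a critical point. By Lemmas \ref{special} and \ref{routes}(2), that critical point is $c_2$.

Use a local coordinate $v$ centered at $c_2(f)$. For some $k$, the map $\Psi=f_0^k\circ\psi$ satisfies $\Psi(y)=0$ and $\Psi'(y)\ne0$. Moreover
\[
z(f^m(v))=t+A(f)v^2+O(v^3),\qquad A_0=A(f_0)\ne0.
\]
Replacing $m$ by $m+p$ multiplies $A_0$ by $\omega$. As $q\ge5$, we may assume
\begin{equation}\label{dir}
|\arg(iA_0\Psi'(y)^2)|\le\pi/5 .
\end{equation}

Straighten the end of the route so that $f_0^{m+k}$ maps it onto a segment of a ray $Z\in i\mathbb R_+$. Cut the route at a point $\psi(y_0)$ of this last piece, and put $r=|y_0-y|$. We obtain a road $\xi$ ending at $y_0$. Take $r$ so small that $|\Psi'/\Psi'(y)-1|<1/100$ on $B(y,10r)$, and so that $\xi$ and the vertical half-line above $\xi(0)$ avoid $B(y,0.9r)$. Move the endpoint so that $z_0=z(f^{m+k}(\varrho_f(1)))$ is independent of $f$. This point is in the trap, so Proposition \ref{reach}(1) also holds at $s=1$.

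Put
\[
b=-qR^{1+1/q}A_0\Psi'(y),\qquad X=bv,\qquad Q=f^k\circ G_f^{n-R}\circ f^m .
\]
Let $a_0$ be the $X$-coordinate of $f^k(\varrho_f(1))$, so that $|a_0|\asymp|b|$. Suppose $\lambda(f)=\lambda_n(\sigma)$ and $t(f)=z_R(u)$, with $|u+\sigma-y|<2r$. Near $t$ we have $dZ/dz=-qR^{1+1/q}(1+o(1))$. So \eqref{transit} gives
\begin{equation}\label{quad}
Q(X)=c+X^2e^{E(X)},\qquad |E|\le\tfrac1{10}\ \text{ for }|X|^2\le4|a_0|,\qquad c=b\big(\Psi(u+\sigma)+o(1)\big).
\end{equation}
When $c$ and $X$ are bounded, $u+\sigma=y+o(1)$ and $E=o(1)$.

\smallskip
\emph{Step 2: a path in $\HH$.} Consider the segment $[z_0,0]$ followed by $\Lambda_f$. Lift it under $f^m$ to a path $\Pi_f$ in the $X$-plane starting at $a_0$. Let $a_*$ be the point of $\Pi_f$ over $\alpha(f)$, and let $a_1$ be its endpoint. Then $Q(a_1)=a_0$. The part from $a_0$ to $a_*$ is always defined. The rest is defined when $|u+\sigma-y|<r/2$, because $\Lambda_f$ then avoids the critical value $t$. On this second part $|\Pi_f|=o(|b|)$. When $\sigma=i\delta_0$, the path $\Pi_f$ lies in the basin.

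There is a constant $C$, independent of $R$, such that
\begin{equation}\label{bounds}
|b|^{1/2}/C\le|\Pi_f|\le2|a_0|,\qquad\text{and the argument along $\Pi_f$ varies by at most $C$.}
\end{equation}
Indeed, $X^2$ is nearly $b^2(z-t)/A_0$, and $|z-t|\ge1/(C|b|)$ along the path. The argument of $z-t$ varies by at most $\pi$ on the segment. On $\Lambda_f$, the argument of $Z(z)-Z(t)$ varies boundedly, since in the $Z$-coordinate $\Lambda_f$ is a half-line followed by an approximate translate of $\xi$. The quotient $(z-t)/(Z(z)-Z(t))$ is an average of values of $dz/dZ$, so it stays in a sector of opening less than $\pi$.

Put $X_j=Q^j(0)$, so $X_1=c$. Proposition \ref{reach}(1) gives a map in $\HH$ with $\sigma=i\delta_0$ and $X_1=a_0$. At \emph{stage $N$}, we keep $\sigma$ fixed and let $X_N$ run along $\Pi_f$, subject to $|X_j|^2<4|a_0|$ for $j<N$. At the end of the stage $X_N=a_1$, so $X_{N+1}=a_0$ and the next stage begins.

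The lifting principle applies at every stage. In stage $1$, \eqref{quad} gives $|u+\sigma-y|\le1.2r$, and $u+\sigma=y+o(1)$ once $a_*$ is reached. In later stages $|c|^2\le4|a_0|$, so again $u+\sigma=y+o(1)$. Equality $|X_j|^2=4|a_0|$ cannot occur, because it would force $|X_{j+1}|>3|a_0|$. All these maps are hyperbolic, so they lie in $\HH$.

Fix a small $\varepsilon>0$, before $R$. Stop at the stage $N$ for which $\varepsilon\le2^{1-N}\log|b|<2\varepsilon$, at the moment when $X_N=a_*$. Now $c_2$ lands on $\alpha(f)$. Keeping $X_N=a_*$, lower $\sigma$ from $i\delta_0$ to $i/n$. The same bounds hold, and we stay in $\HH$ by Proposition \ref{surface}.

\smallskip
\emph{Step 3: the position of $c$.} No $X_j$ vanishes along this path of maps, since $c_2$ is not periodic. Choose the continuous logarithm on $\Pi_f$ for which $\log a_0-2\log a_1$ is the principal logarithm of $a_0/a_1^2\approx1$. Its imaginary part is bounded independently of $R$, by \eqref{bounds}. During stage $j$ let $L_j$ be this logarithm of $X_j$, and afterwards continue $L_j$ continuously. Then
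\begin{equation}\label{sum}
2^{1-N}L_N=L_1+\sum_{j<N}2^{-j}\ell_j,\qquad \ell_j=L_{j+1}-2L_j=\log\big(e^{E(X_j)}+c/X_j^2\big).
\end{equation}
Each $\ell_j$ is the principal logarithm when it is first defined.

At every stage $N'\le N$ we have $2^{1-N'}\log|X_{N'}|\ge\varepsilon/3$, by \eqref{bounds}. If $|c|\le10$ and $|X_j|\le100$, then \eqref{quad} gives $\log|X_{N'}|\le C2^{N'-j}$. So such an index $j$ is at most some $J=J(\varepsilon)$. If $|c|\ge10$, then $|X_j|\ge|c|$ for all $j$. Consequently, for $j>J$ the logarithm $\ell_j$ stays principal, with $|\ell_j|\le1$. Also, whenever $|c|\le10$, the point $c$ lies in a fixed compact subset of the complement of the Mandelbrot set $\mathbf M$.

For the polynomials $X^2+c$, the functions $\log(1+c/X_j^2)$ have single-valued branches on $\widehat\C\setminus\mathbf M$ that vanish at $\infty$. By continuity along the path, each fixed $\ell_j$ differs from the corresponding branch by $o(1)$ when $|c|\le10$. At the end of the path we do have $|c|\le10$, since $2^{1-N}\log|X_N|\le3\varepsilon$.

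So the right side of \eqref{sum} is $\log\Phi_{\mathbf M}(c)+o(1)$, where $\Phi_{\mathbf M}$ is the standard uniformization of $\C\setminus\mathbf M$. The left side has real part in $[\varepsilon/3,3\varepsilon]$ and imaginary part $o(1)$. Hence $c=c_0+o(1)$, where $c_0$ lies in a compact subinterval of $(1/4,\infty)$. This interval depends only on $\varepsilon$, and it tends to $1/4$ as $\varepsilon\to0$.

\smallskip
\emph{Step 4: the path $\Gamma$.} Fix $R$ large, let $n\to\infty$, and take a limit $f_*\in S_\omega$. Then $\sigma_*=0$ is a phase of $\HH$ at $f_*$. By the computation leading to \eqref{quad}, the maps
\[
Q_\sigma=f_*^k\circ\psi_{f_*}\big(\phi_{f_*}\circ f_*^m-R+\sigma\big)
\]
equal $X^2+c_0+\Delta+o(1)$ when $X$ and $\Delta=b\Psi'(y)\sigma$ are bounded. By \eqref{dir}, the upper half-plane of $\sigma$ corresponds to a half-plane of $\Delta$ whose inner normal is within $\pi/5$ of the negative real axis.

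Let $\Gamma$ be the closed semicircle $|\Delta|=10(c_0-1/4)$ in this half-plane. On it, $|\arg(c_0+\Delta-1/4)|\ge\pi/4$. The main cardioid has an inward cusp at $1/4$. So for small $\varepsilon$, the points $c_0+\Delta$ lie in a compact subset of its interior. Hence $Q_\sigma$ has an attracting fixed point near $c_2$ for every $\sigma\in\Gamma$.

If some $\sigma\in\Gamma$ were a phase, Lemma \ref{gate}(1) would give maps in $\HH$ near $f_0$ with an attracting cycle passing close to $c_2$. This contradicts Lemma \ref{cycles}.
\end{proof}

\section{Basins of degree two}\label{top}

For the rest of the paper we are in Case II. This section concerns only the hyperbolic map $g$, and $G=g^p$. Let $\mathcal A$ be the union of the basins of \emph{all} free cycles of period $p$. We need all of them because two such cycles could exchange their roles within $\HH$. The map $G$ has degree two on each periodic component of $\mathcal A$.

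Write $\Omega_i=g^i(\Omega)$, with indices modulo $p$. Choose Carath\'eodory loops $\gamma_i:\mathbb R/\mathbb Z\to\partial\Omega_i$ such that
\[
g(\gamma_0(\theta))=\gamma_1(2\theta),\qquad g(\gamma_i(\theta))=\gamma_{i+1}(\theta)\quad(i\ne0).
\]
Put $x_n=\gamma_0(1/(2^n-1))$. Angle doubling has only one cycle with rotation number $1/q$, so $x$ lies in the $G$-orbit of $x_q$.

\subsection{Accesses and arcs}

\begin{lemma}\label{unique}
For large $n$, the point $x_n$ has only one access from $\Omega_0\cup\dots\cup\Omega_{p-1}$.
\end{lemma}

\begin{proof}
The access of angle $0$ at $\gamma_i(0)$ is fixed by $G$. So all accesses there are fixed, and those from the components $\Omega_j$ have angle $0$. In particular $\gamma_0(1/2)\ne\gamma_0(0)$. Suppose infinitely many $x_n$ have a second access from $\Omega_j$. The cycles of angles $2^k/(2^n-1)$ accumulate exactly on $0$ and the numbers $2^{-k}$.

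If $j=0$, apply $G$ until the two angles are at distance at least $1/3$, and pass to a limit. We get two accesses from $\Omega_0$, one of them with dyadic angle, at the same point. Iterating gives two accesses from $\Omega_0$ at $\gamma_0(0)$, a contradiction.

If $j\ne0$, then in the limit $\gamma_0(0)=\gamma_j(\theta)$ and $\gamma_0(1/2)=\gamma_j(\theta')$ for some $\theta,\theta'$. Applying $g$ gives $\gamma_1(0)=\gamma_{j+1}(\theta)=\gamma_{j+1}(\theta')$. So $\theta=\theta'=0$ and $\gamma_0(0)=\gamma_0(1/2)$, again a contradiction.
\end{proof}

The next lemmas use the way the Jordan curves in $\partial\Omega$ map over one another. For related results see \cite{CGZ}.

\begin{lemma}\label{loop}
There is $r_1>0$ such that every arc $I\subset\partial\Omega$ has a subarc which an iterate of $G$ maps onto a Jordan curve of diameter at least $r_1$, identifying the endpoints and nothing else.
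\end{lemma}

\begin{proof}
Suppose all iterates are injective on $I$. By expansion, $\partial\Omega$ then contains arbitrarily many disjoint arcs of a definite diameter. Arbitrarily many of them contain crosscuts of one round annulus of definite size. Each crosscut meets the middle circle at a point $\gamma_0(\theta)$. Two non-adjacent crosscuts have nearly equal angles $\theta$. The corresponding points are joined through $\Omega$ by a path too short to leave the annulus. This path meets a third crosscut, which is impossible.

Take the least $n$ for which $G^n|_I$ is not injective, and a minimal subarc $I'$ whose endpoints have the same image. Then $G^n(I')$ is a Jordan curve. The endpoints of $G^{n-1}(I')$ are distinct and have the same image, so they are a definite distance apart. This gives the bound on the diameter.
\end{proof}

\begin{lemma}\label{shared}
If $\Omega'\ne\Omega$ is a periodic component of $\mathcal A$, then $\partial\Omega\cap\partial\Omega'$ contains no arc.
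\end{lemma}

\begin{proof}
The intersection is $G$-invariant. If it contains an arc, then it contains a Jordan curve $C$, by Lemma \ref{loop}. Every point of $C$ is accessible from both components. They lie on opposite sides of $C$, since otherwise we could embed $K_{3,3}$ in the sphere. So the intersection equals $C$. Then $G|_C$ is a covering of $C$, and by Lemma \ref{loop} its degree is at least two.

Only countably many points of $C$ have more than one access from $\Omega$, because these points cut off disjoint intervals of angles. Let $\gamma_0(\theta)\in C$ have just one. Its preimages in $C$ must be $\gamma_0(\theta/2)$ and $\gamma_0(\theta/2+1/2)$, and each of them again has just one access from $\Omega$. By induction, a dense set of angles lands on $C$. So $\partial\Omega=C$, and likewise $\partial\Omega'=C$. Then $g$ has only two Fatou components, which contradicts the existence of $c_2$.
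\end{proof}

\subsection{Periodic points accessible from outside}
Let $w$ be a repelling fixed point of a rational map $F$, with multiplier $\kappa$. Let $L$ be a Poincar\'e function, so that $L(0)=w$ and $L(\kappa v)=F(L(v))$. Suppose $L(1)=w$ and $L'(1)\ne0$, so that the points $L(\kappa^{-j})$ form a homoclinic orbit. Let $\chi$ be the germ with $\chi(0)=1$ and $L\circ\chi=L$.

For large $n$, the equation $\chi(v)=\kappa^nv$ has a unique small solution $v_n$, and $y_n=L(v_n)$ is fixed by $F^n$. We call $(y_n)$, or any subsequence of it, a \emph{homoclinic sequence}. Its members are characterized by following the homoclinic orbit and making one excursion from $w$ per period.

An \emph{invariant curve} at a repelling periodic point is a curve landing there that is the union of the successive images of a compact \emph{fundamental segment} under a contracting inverse branch.

\begin{lemma}\label{centers}
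There is a homoclinic sequence $y_n\in\partial\Omega$ for an iterate of $G$, independent of $q$, such that one of the following holds.
\begin{enumerate}
\item[(a)] Each $y_n$ has an invariant curve in a periodic component $\Omega^*$ of $\mathcal A$ that belongs to another cycle.
\item[(b)] Each $y_n$ has an invariant curve disjoint from the closures of all periodic components of $\mathcal A$. Moreover, for large $q$ the point $x$ has exactly one access from $\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points $x_n$ form a homoclinic sequence for $w=\gamma_0(0)$. If infinitely many of them lie on the boundary of one component $\Omega^*$ as in (a), we are done, because accesses at periodic points are periodic. Otherwise Lemma \ref{unique} gives the last assertion of (b).

Call a Jordan domain a \emph{bead} if it is disjoint from $\Omega$ and its boundary lies in $\partial\Omega$. Beads are components of $\widehat\C\setminus\overline\Omega$, so only finitely many have diameter at least $r_1$. Say that an arc \emph{covers} such a bead $D$ if it has a subarc mapped onto $\partial D$ as in Lemma \ref{loop}. The common image of the endpoints is the \emph{break point}.

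Choose an arc that covers the fewest beads, and let $D$ be one of these beads. All subarcs of the chosen arc then cover $D$. Pushing forward, we see that every arc in $\partial D$ covers $D$.

Fix two disjoint arcs in $\partial D$, covering $D$ with break points $b_1$ and $b_2$. Any break point misses one of these two arcs. By composing, every arc in $\partial D$ covers $D$ with break point $b_1$ or $b_2$.

By Lemma \ref{shared}, there is an arc $I_0\subset\partial D\setminus\{b_1,b_2\}$ inside a small ball $B$ that misses the closures of the other periodic components of $\mathcal A$. Every subarc of $I_0$ has a subarc that an iterate of $G$ maps homeomorphically onto $I_0$. Taking two tiny disjoint subarcs and passing to powers, we get inverse branches $g_1,g_2:B\to B$ of one iterate of $G$. They have disjoint, relatively compact images, and they map $I_0$ into its interior.

Let $D_B$ be the component of $D\cap B$ adjacent to $I_0$. The complement of $\overline\Omega$ is backward invariant, and $\Omega$ accumulates on $I_0$ from the side opposite to $D$. Hence $g_i(D_B)\subset D_B$. The fixed points $y_n\in I_0$ of $g_1^{n-1}\circ g_2$ form a homoclinic sequence. A path in $D_B$ from a point to its image under $g_1^{n-1}\circ g_2$ is a fundamental segment of the required curve.
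\end{proof}

We take $q$ so large that the conclusion of Lemma \ref{centers} holds and the point $w$ of this sequence is not in the cycle of $x$.

\subsection{Opening the Julia set at $x$}
Let $B_r$ be the union of the disks of radius $r$ about the points of the cycle of $x$. Put
\[
Y_r=\mathcal A\cup\bigcup_{j\ge0}g^{-j}(B_r).
\]

\begin{lemma}\label{open}
In case \textup{(b)}, for every $\varepsilon>0$ there is $r>0$ with the following property. For each periodic component $\Omega'$ of $\mathcal A$, the component of $Y_r$ containing $\Omega'$ lies within $\varepsilon$ of $\Omega'$.
\end{lemma}

\begin{proof}
Use a metric in which $g$ expands near $J(g)$. Say that a path is \emph{$\varepsilon$-shadowed} if it is uniformly within $\varepsilon$ of a path in $\mathcal A$, its \emph{shadow}. It suffices to prove, for small $\varepsilon$, that every path in $Y_r$ is $\varepsilon$-shadowed.

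We claim that there is $\vartheta\in(0,1/4)$ with the following property. For each iterated preimage $y$ of $x$ and all sufficiently small $\varepsilon$, there is a connected open set $U_y\subset\mathcal A\cap B(y,\varepsilon/4)$ that contains the initial point of every path in $\mathcal A$ going from $B(y,\vartheta\varepsilon)$ out of $B(y,\varepsilon/4)$.

Consider first $y=x$ and one value of $\varepsilon$. Only finitely many Fatou components contain such paths. Points of these components that tend to $x$ must tend to the unique access, and a small neighborhood of that prime end serves as $U_x$. This gives $\vartheta$ at one scale. Pulling back with bounded distortion gives the claim at all smaller scales and at the preimages.

Choose $k$ so that the inverse branches of $g^k$ contract by the factor $\vartheta/2$ near $J(g)$. Let $P$ be the finite set of points that reach the cycle of $x$ in fewer than $k$ steps. Take $\varepsilon$ small enough for the claim at all $y\in P$, and so that the balls $B(y,\varepsilon)$ are disjoint. Take $r$ so small that $B'=\bigcup_{j<k}g^{-j}(B_r)$ lies in the union of the balls $B(y,\vartheta\varepsilon/2)$. Then $Y_r$ is the increasing union of the open sets
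\[
Y^0=\mathcal A,\qquad Y^{i+1}=g^{-k}(Y^i)\cup B' .
\]

Assume that paths in $Y^i$ are $\varepsilon$-shadowed. By interpolation, a shadow can be made to agree with its path wherever the path is at distance at least $3\varepsilon$ from $J(g)$. Lifting, we see that paths in $g^{-k}(Y^i)$ are $\vartheta\varepsilon/2$-shadowed.

Cut a path in $Y^{i+1}$ into pieces that lie alternately in $B'$ and in $g^{-k}(Y^i)$. Consider a piece of the second kind with an endpoint near $y\in P$. Either its shadow stays in $B(y,\varepsilon/4)$, so that the piece stays in $B(y,\varepsilon/2)$, or the corresponding endpoint of the shadow lies in $U_y$. Keep the shadows of the latter sort, and join consecutive ones by paths in the sets $U_y$. The result is an $\varepsilon$-shadow of the whole path. This completes the induction.
\end{proof}

\section{Captured critical points}\label{cap}

The map $h$ is injective on the closure of the homoclinic orbit in Lemma \ref{centers}, and the image contains no critical or parabolic point. So the points $h(y_n)$ form a homoclinic sequence for an iterate of $f_0^p$.

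\subsection{Non-constant multipliers}
The following proof adapts a construction of Eremenko \cite{Er}; compare Buff and Epstein \cite{BE}.

\begin{lemma}\label{mult}
On each branch of $S_\omega$ through $f_0$, only finitely many of the points $h(y_n)$ have constant multiplier.
\end{lemma}

\begin{proof}
Parametrize the branch by $a$ in a small disk. Write $F_a,\kappa_a,L_a,\chi_a$ for the continued objects, with $L_a(1)=L_a(0)$. Let $v_a(\zeta)$ be the small solution of $v=\zeta\chi_a(v)$, and put $m_a(\zeta)=\zeta\chi_a'(v_a(\zeta))$. The $n$th multiplier is $1/m_a(\kappa_a^{-n})$.

Suppose infinitely many of these are constant. Since $m_a(\zeta)\sim\chi_a'(0)\zeta$, the modulus $|\kappa_a|$ is constant, and hence so is $\kappa_a=\kappa$. By the identity theorem, $m_a$ does not depend on $a$. We have $\zeta v_a'/v_a=1/(1-m_a)$ and $v_a\sim\zeta$. So $v_a$, and with it $\chi_a=\chi$, does not depend on $a$.

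Fix two parameters $a$ and $b$. Let $\Sigma$ be the Riemann surface of germs of irreducible curves traced by $(L_a,L_b):\C\to\widehat\C^2$. Then $(L_a,L_b)=(\pi_a,\pi_b)\circ\Theta$, where $\Theta:\C\to\Sigma$ is holomorphic and onto. Thus $\Sigma$ is a sphere, a torus, $\C$ or $\C^*$.

The finite map $F_a\times F_b$ acts on germs. It induces a holomorphic map $Q:\Sigma\to\Sigma$ with fibers of bounded size, such that
\[
Q(\Theta(v))=\Theta(\kappa v),\qquad \pi_a\circ Q=F_a\circ\pi_a,\qquad \pi_b\circ Q=F_b\circ\pi_b .
\]
Both $L_a$ and $L_b$ are invariant under $\chi$, so $\Theta(1)=\Theta(0)$. For large $j$, the map $Q^j$ therefore identifies the distinct points $\Theta(\kappa^{-j})$ and $\Theta(0)$. Hence $Q$ has finite degree at least two.

Near a puncture of $\Sigma$, the map $Q^2$ is conjugate to $\zeta\mapsto\zeta^D$ with $D\ge2$. Suppose $\pi_a$ has an essential singularity there. Then $\pi_a(\zeta)$ lies in the parabolic basin for some $\zeta$. The function $\phi_a\circ\pi_a$ takes the same value at $\zeta$ and at $\zeta'\zeta$ whenever $\zeta'^{D^j}=1$. So it is constant near $\zeta$, which is absurd. The same holds for $\pi_b$. Thus we may fill in the punctures and assume that $\Sigma$ is compact.

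The fiber of $\pi_b$ over a periodic point of $F_b$ is now finite, so it contains a periodic point of $Q$. It follows that each multiplier of $F_b$ has a positive power equal to a positive power of a multiplier of $F_a$. Only countably many numbers have this property. So, as $b$ varies, all multipliers are constant. Outside the Latt\`es maps, the multipliers determine the conjugacy class up to finitely many choices \cite{Mc87}. This contradicts our normalization.
\end{proof}

Fix $n$ so that $y_n$ is not in the cycle of $x$ and $h(y_n)$ has non-constant multiplier on every branch of $S_\omega$. The invariant curve of Lemma \ref{centers} is carried by $h$ to an invariant curve at $h(y_n)$. We continue it to nearby maps by moving a fundamental segment slightly and pulling back. Let $\kappa(f)$ be the multiplier of the iterate that preserves this curve. It is non-constant on every branch of $S_\omega$.

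\subsection{A curve that the immediate basins avoid}
For $f\in\HH$, let $O(f)$ be the union of the immediate basins of its free cycles of period $p$. This set is forward invariant.

\begin{lemma}\label{protect}
There is an iterated $G$-preimage $y\in\partial\Omega$ of $y_n$ with the following property. Let $A$ be the pullback to $h(y)$ of the invariant curve at $h(y_n)$. For $f_*\in S_\omega$ near $f_0$, every compact subarc of the continuation $A(f_*)$ has a neighborhood that is disjoint from $O(f)$ for all $f\in\HH$ near $f_*$.
\end{lemma}

\begin{proof}
\emph{Case \textup{(a)}.} The preimages of $y_n$ are dense in $\partial\Omega$. By Lemma \ref{shared}, we can choose $y$ outside the closures of the other periodic components of $\mathcal A$. Then $A$ lies in a strictly preperiodic Fatou component of $f_0$. Let $N$ be a compact connected neighborhood, within that component, of the first segment of $A$.

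Take a small invariant disk $D$ about the attracting point of $h(\Omega^*)$, and $k$ with $G^k(N)\subset D$. The component of $G^{-k}(D)$ containing $D$ has degree $2^k$, and it is not the component containing $N$. This persists for $f$ near $f_0$. If $f\in\HH$, then $G_f^k$ has degree exactly $2^k$ on each component of $O(f)$. So $N$ is disjoint from $O(f)$.

For $f$ near $f_*$, a neighborhood of any given compact subarc of $A(f_*)$ lies in the same Fatou component as $N$. This proves the lemma in case (a).

\smallskip
\emph{Case \textup{(b)}.} Take $y=y_n$. By Lemma \ref{open}, choose $r$ so that a fundamental segment of the curve at $y_n$ avoids the closure of each component of $Y_r$ that contains a periodic component of $\mathcal A$.

The set $Y_r$ contains all the stars. So $E=h(\widehat\C\setminus Y_r)$ is compact and forward invariant under $f_0$, and it contains no critical or parabolic point of $J(f_0)$. Hence $f_0$ is expanding on $E\cap J(f_0)$ \cite{Man}. The rest of $E$ lies in the basins of cycles that are not free cycles of period $p$.

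Let $N$ be a small compact neighborhood of the fundamental segment of $A$. Each point of the parabolic cycle, and each point of a free cycle of period $p$, is separated from $N$ by a compact subset of $E\setminus N$. Namely, take the image under $h$ of the boundary of the corresponding component of $Y_r$.

We show that this separation persists. Choose a metric in which $f_0$ expands near $E\cap J(f_0)$. Let $\rho:E\to[0,1]$ be continuous, equal to $1$ near $E\cap J(f_0)$, and supported where $f_0$ expands. Work in an affine chart containing $E$. For $f$ near $f_0$, consider the operator
\[
\theta\longmapsto\Big(z\mapsto(1-\rho(z))\,z+\rho(z)\,f_z^{-1}\big(\theta(f_0(z))\big)\Big),
\]
where $f_z^{-1}$ is the inverse branch of $f$ with values near $z$. It is a contraction on the continuous maps $\theta:E\to\C$ close to the inclusion. Its fixed point $\theta_f$ tends to the inclusion as $f\to f_0$.

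Where $\rho=1$, we have $f\circ\theta_f=\theta_f\circ f_0$. Where $\rho<1$, the point $\theta_f(z)$ lies in the basin of a cycle that is not a free cycle of period $p$. So the orbit of a point of $\theta_f(E)$ either stays near $E$ or enters such a basin. By Lemma \ref{cycles}, $\theta_f(E)$ is disjoint from $O(f)$ when $f\in\HH$.

If a compact set separates two points, so does its image under any continuous map close enough to the inclusion. Hence $N\cap O(f)=\emptyset$ for all $f\in\HH$ near $f_0$. Every point of $A(f_*)$ is mapped into the interior of $N$ by an iterate, and $O(f)$ is forward invariant. The lemma follows.
\end{proof}

The conclusion of Lemma \ref{protect} passes to all univalent pullbacks of $A$, again by forward invariance.

\subsection{The spiral}

\begin{proof}[Proof of the Main Lemma in Case II]
\emph{Step 1: roads to preimages of $h(y)$.} The point $y$ has an access from $\Omega$, which an iterate maps to a periodic access at $y_n$. Centers accumulate on every prime end of $\Omega$. So there is an invariant curve in the periodic access whose fundamental segment joins two centers. By Lemma \ref{routes}(1), there is an infinite route $\varrho$ from $\alpha$ to $h(y)$.

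In Case II, no vertex of $h(\Omega)$ has a critical point in its orbit. So Lemma \ref{routes}(3) gives a road $\xi$ that ends over a preimage of $h(y)$ and whose stops accumulate at $1$.

We can make $\im\xi(1)$ take infinitely many values. Take a vertex $\psi(w_0)$ on this road. An iterate of $G$ composed with $\psi$ maps a neighborhood of $w_0$ conformally onto a neighborhood of $\alpha$. Follow the road to $w_0$, and continue along the pullback of one of the small routes $\varrho_j$. This gives new roads. Their endpoints tend to $w_0$ along $q\ge5$ equally spaced directions, which proves the claim.

\smallskip
\emph{Step 2: a non-real multiplier.} Over the sector $|\arg t|<\pi/q$ near $0$, the curve $S_\omega$ consists of finitely many sheets, say $\nu$. On each sheet, $\kappa$ is a non-constant Puiseux series in $t$. Put $t=z_R(u)$. Then on each sheet
\begin{equation}\label{affine}
\frac{d\kappa}{du}(u)\Big/\frac{d\kappa}{du}(0)\longrightarrow1\qquad\text{as }R\to\infty,
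\end{equation}
uniformly for bounded $u$.

Choose $2\nu+1$ roads $\xi_i$ as in Step 1, with distinct values of $\im\xi_i(1)$. Choose real numbers $\sigma_i$ so that no three of the points $\xi_i(1)-\sigma_i$ are collinear. For large $R$, Proposition \ref{reach}(2) gives $2\nu+1$ maps in $S_\omega$, at $u=\xi_i(1)-\sigma_i+o(1)$. Three of them lie on the same sheet. By \eqref{affine}, their values of $\kappa$ are not collinear, so one of these values is not real. Let $f_*$ be that map, $\sigma_*$ its phase, and $\varrho_f$ its road.

\smallskip
\emph{Step 3: the path $\Gamma$.} The map
\[
\mathcal L(\sigma)=\psi_{f_*}\big(\phi_{f_*}(t(f_*))-R+\sigma\big)
\]
is conformal near $\sigma_*$ and sends $\sigma_*$ to $\varrho_{f_*}(1)$. Pull $A(f_*)$ back to $\varrho_{f_*}(1)$, and then by $\mathcal L$. We get a curve landing at $\sigma_*$ that is invariant under a conformal germ with derivative $1/\kappa(f_*)\notin\mathbb R$. So a continuous argument of $\sigma-\sigma_*$ is unbounded along it.

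The curve therefore has a compact subarc $\Gamma$ in the closed upper half-plane that joins a real point on one side of $\sigma_*$ to a real point on the other side. This subarc separates $\sigma_*$ from $\infty$ in the closed upper half-plane.

Suppose $\sigma\in\Gamma$ is a phase, realized by maps $f_j\in\HH$ and integers $n_j$. Let $c_{2,j}$ be a critical point of $f_j$ tending to $c_2(f_*)$. By Lemma \ref{gate}(1),
\[
G_{f_j}^{n_j-R}\big(f_j^m(c_{2,j})\big)\longrightarrow\mathcal L(\sigma).
\]
By Lemma \ref{protect}, this point is not in $O(f_j)$ for large $j$.

On the other hand, the number of critical points that are not attracted to free cycles of period $p$ is constant on $\HH$. For $f_j$, this number is already accounted for by the continuations of the critical points of $f_0$ in the basins of the other cycles. So $c_{2,j}$ is attracted to a free cycle of period $p$. The number of steps that such a critical point needs to enter $O(f)$ is bounded on $\HH$, because all maps in $\HH$ act in the same way on their Fatou components. Since $n_j\to\infty$, we have a contradiction. Hence $\Gamma$ contains no phase.
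\end{proof}

\end{document}
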